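\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Totally positive algebraic integers of given trace]{The number of totally positive algebraic integers of given degree and trace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an asymptotic formula for the number of totally positive algebraic integers of degree $n$ and trace $t$, as $n\to\infty$ with $t/n$ bounded. For $t/n>e$ the number of their minimal polynomials is asymptotic to the volume of the corresponding set of real polynomials, times a theta series. For $\lambda_*<t/n<e$, where $\lambda_*=2.23\ldots$, the volume is too large by a factor $e^{cn^2}$, a second explicit formula holds, and almost all of these algebraic integers are units. Both thresholds are sharp. The proof rests on bounds for the characteristic function of a growing number of traces of a random matrix, obtained by the complex change of variables used by Courteaut and Johansson in \cite{CJ}.
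\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $A(n,t)$ be the number of monic irreducible polynomials in $\Z[x]$ of degree $n$ whose roots are positive and have sum $t$. Thus there are $nA(n,t)$ totally positive algebraic integers of degree $n$ and trace $t$. Schur \cite{Schur} showed that $A(n,t)=0$ for large $n$ if $\lambda=t/n$ stays below $\sqrt e$, and Siegel \cite{Siegel} raised this to $1.7336\ldots$ by using that the norm is at least one. Finding the best constant is the Schur--Siegel--Smyth trace problem. Smith \cite{Smith} proved that it is smaller than $2$, and it is now known to lie between $1.79$ and $1.8216$, see \cite{OS}.

Above this constant the question is how many such algebraic integers there are. Smyth \cite{Smyth} listed those with $t-n\le6$. When the degree is fixed and the region is dilated, counts of this type are asymptotic to a volume; see DiPippo and Howe \cite{DH} for Weil polynomials. For growing degree the strongest result we know is due to Orloski and Sardari \cite{OS}. They showed that the number of polynomials whose roots follow an admissible H\"older measure of logarithmic energy $I$ is $\exp(\frac12In^2+O(n^{2-\delta}))$ for some $\delta>0$. In this paper we determine $A(n,t)$ up to a factor $1+o(1)$, for every ratio $\lambda>2.23\ldots$ other than $e$.

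The answer changes at $\lambda=e$ for a simple reason. A typical real polynomial with $n$ positive roots of mean $\lambda$ has constant term about $(\lambda/e)^n$, and for $\lambda<e$ no irreducible integer polynomial can imitate it.\\

To state the results put $y=1$ if $\lambda\ge e$, and for $1<\lambda<e$ define $y\in(0,1)$ by
\[
\log\lambda=1+\frac{1-y}{y}\log(1-y)=\sum_{k\ge1}\frac{y^k}{k(k+1)} .
\]
Let $\lambda_*=2.23\ldots$ be the unique zero in $[7/4,e]$ of
\begin{equation}\label{lstar}
(1+y)(\log\lambda-1)+y\log y+1/\lambda .
\end{equation}
Set $\beta=1/(2\lambda y)$ and $\gamma=(1-y)/(2y)$, and write $\Delta(\x)=\prod_{j<k}(x_k-x_j)$. We denote by $\PP$ and $\E$ the probability and expectation for the Laguerre orthogonal ensemble
\begin{equation}\label{LOE}
\frac{e^{n\beta t}}{n!\,Z_n}\,|\Delta(\x)|\prod_{j=1}^n x_j^{\gamma n}e^{-n\beta x_j}\,d\x,\qquad \x\in(0,\infty)^n .
\end{equation}
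By Selberg's integral \cite{Forrester},
\begin{equation}\label{Z}
Z_n=e^{n\beta t}(n\beta)^{-\frac{n(n+1)}2-\gamma n^2}\pi^{-\frac n2}\prod_{j=1}^n\Gamma\Big(\frac j2\Big)\Gamma\Big(\gamma n+\frac{j+1}2\Big).
\end{equation}
The points $x_j$ follow the Marchenko--Pastur law with mean $\lambda$ and ratio $y$,
\[
d\mu=\frac{\sqrt{(a_+-x)(x-a_-)}}{2\pi\lambda yx}\,dx\quad\text{on }J=[a_-,a_+],\qquad a_\pm=\lambda(1\pm\sqrt y)^2 .
\]
For a function $f$ on $J$ write $f(\lambda|1+\sqrt y e^{i\theta}|^2)=f_0+2\sum_{k\ge1}f_k\cos k\theta$ and
\[
\mathfrak m(f)=\sum_{k\ge1}f_{2k}-\sum_{k\ge1}(-\sqrt y)^kf_k,\qquad \sigma^2(f)=2\sum_{k\ge1}kf_k^2 .
\]
Define the necklace polynomials $M_k$ by $x^k=\sum_{j\mid k}jM_j(x)$. If $\lambda>e$, let $\mathcal M$ be the group generated by $M_k(x)$, $k\ge2$, and let $\mathcal L=\R x$. If $\lambda<e$, add the generators $M_k(1/x)$, $k\ge1$, and let $\mathcal L=\R x+\R\log x$. Let $f^\perp$ be the element of $f+\mathcal L$ on which $\sigma^2$ is smallest, and put
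\begin{equation}\label{Theta}
\Theta_{n,t}=\sum_{f\in\mathcal M}\exp\Big(2\pi i\Big(n\int f\,d\mu+\mathfrak m(f^\perp)\Big)-2\pi^2\sigma^2(f^\perp)\Big).
\end{equation}
In the range of the next two theorems $|\Theta_{n,t}-1|<10^{-20}$, see Lemma \ref{theta}.

\begin{thm}\label{main1}
Let $n\to\infty$ with $t/n$ in a compact subset of $(e,\infty)$. Then
\[
A(n,t)=(\Theta_{n,t}+o(1))\,v_n(t),\qquad v_n(t)=\frac{1!\,2!\cdots(n-1)!}{2^{n(n-1)/2}}\,\frac{t^{q-1}}{(q-1)!},\quad q=\frac{n(n+1)}2 .
\]
The proportion of units among the totally positive algebraic integers of degree $n$ and trace $t$ tends to $0$.
\end{thm}

Here $v_n(t)$ is the volume of the set of monic real polynomials with $n$ positive roots of sum $t$. Below $e$ we obtain the following.

\begin{thm}\label{main2}
Let $n\to\infty$ with $t/n$ in a compact subset of $(\lambda_*,e)$, and put $\Lambda=-\log(1-y)$. Then
\[
A(n,t)=(\Theta_{n,t}+o(1))\,\frac{Z_n}{4\pi\lambda\sqrt{y(\Lambda-y)}}\exp\Big(-\frac y4-\frac{(\Lambda-2y)^2}{16(\Lambda-y)}\Big).
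\]
The proportion of units among the totally positive algebraic integers of degree $n$ and trace $t$ tends to $1$.
\end{thm}

Neither formula holds below its threshold.

\begin{prop}\label{sharp}
For $t/n$ in a compact subset of $[7/4,e)$ and $n$ large, $A(n,t)\le e^{-cn^2}v_n(t)$. For $t/n$ in a compact subset of $[7/4,\lambda_*)$ and $n$ large, $A(n,t)\le e^{-cn^2}Z_n$. The constant $c>0$ depends on the subset.
\end{prop}

We do not obtain an asymptotic formula at $\lambda=e$, nor for $\lambda\le\lambda_*$. Below $\lambda_*$ the condition $|P(1)|\ge1$ becomes an obstruction, just as $|P(0)|\ge1$ does below $e$.\\

The proof comes from the study of traces of random matrices. To bound their distance in total variation from a Gaussian vector, Johansson and Lambert \cite{JL} and Courteaut and Johansson \cite{CJ} estimate the joint characteristic function of a growing number of traces at all frequencies. They distinguish three regimes, and in the last two they move the eigenvalues into the complex plane, following \cite{J}. Our starting point is that a polynomial has integer coefficients exactly when the power sums of its roots lie in a certain lattice. Poisson summation, in place of Plancherel's theorem, then turns such estimates into a count. This handles about $n^{19/20}$ of the extreme coefficients. The others are rounded by means of polynomials of Chebyshev type, an idea that goes back to Robinson \cite{Rob}.

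Section 1 contains the potential theory and a rough upper bound for the count, based on an argument of Smith. Sections 2, 3 and 4 treat the three regimes of the characteristic function. In Section 5 we sum over the extreme coefficients, and in Section 6 we round the remaining ones and complete the proofs.

\section{Preliminaries}

We let $\lambda$ vary in a compact subinterval of $(e,\infty)$ (\emph{case I}) or of $(\lambda_*,e)$ (\emph{case II}). Positive constants $c,C$ depend only on this interval and may change from line to line, and $n$ is always large. Everything up to and including Lemma \ref{rough} also holds on compact subintervals of $[7/4,e)$.

Parametrize the complement of $J$ by
\begin{equation}\label{zeta}
x=\lambda(1+\sqrt y\zeta)(1+\sqrt y/\zeta),\qquad|\zeta|<1 .
\end{equation}
The Stieltjes transform of $\mu$ is $G(x)=\zeta/(\lambda\sqrt y(1+\sqrt y\zeta))$. Integrating it gives
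\[
U(x):=\int\log|x-s|\,d\mu(s)=\log\frac{\lambda\sqrt y}{|\zeta|}+\frac{\Re\zeta}{\sqrt y}-2\gamma\log|1+\sqrt y\zeta| .
\]
If $y<1$ then $U(0)=0$, by the choice of $y$. On $J$ the potential $U$ agrees with
\[
V(x)=I+\beta(x-\lambda)-\gamma\log x,\qquad I=(1+\gamma)\log\lambda+\tfrac12\log y-\tfrac12 ,
\]
so $I=\int U\,d\mu$. On $(0,\infty)\setminus J$ the function $V-U$ is convex, and it vanishes with its derivative at the adjacent endpoint of $J$. Hence $U\le V$ on $(0,\infty)$. An interval of length $\eta$ has $\mu$-measure at most $C\sqrt\eta$, so $U$ is H\"older continuous with exponent $1/2$ on $\C$.

The expression \eqref{lstar} equals $2yV(1)$. Its derivative with respect to $y$ is $\log(\lambda y)+(1+y-1/\lambda)\frac{d}{dy}\log\lambda$. This is positive for $\lambda\ge7/4$, since then $y>3/4$. Thus $V(1)$ has the sign of $\lambda-\lambda_*$.

For $\x\in\R^k$ let $d(\x)$ be the supremum of $|\frac1k\sum\phi(x_j)-\int\phi\,d\mu|$ over $1$-Lipschitz functions with $|\phi|\le1$. Let $\nu$ be the average of the uniform probability measures on the circles $|z-x_j|=\eta$, and define $\mathcal D_\eta\ge0$ and $\Delta_\eta$ by
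\[
\mathcal D_\eta(\x)^2=-\iint\log|z-w|\,d(\nu-\mu)(z)\,d(\nu-\mu)(w),\qquad \Delta_\eta(\x)=\prod_{j<l}\max(|x_j-x_l|,\eta).
\]
Green's formula and the Cauchy--Schwarz inequality give, for bounded Lipschitz $\phi$ on $\C$,
\begin{equation}\label{dirichlet}
\Big|\int\phi\,d(\nu-\mu)\Big|\le\|\nabla\phi\|_{L^2(\C)}\,\mathcal D_\eta(\x).
\end{equation}
Cutting test functions off outside a neighbourhood of $J$ shows that $d(\x)\le C(\mathcal D_\eta(\x)+\eta)$. The next lemma is the usual concentration argument for logarithmic gases, compare \cite{MMS}.

\begin{lemma}\label{energy}
For $k\le n$, $\x\in\R^k$ and $\eta\le n^{-2}$,
\begin{equation}\label{en}
\log\Delta_\eta(\x)\le k\sum_jU(x_j)-\frac{k^2}2\big(I+\mathcal D_\eta(\x)^2\big)+k\log\frac1\eta .
\end{equation}
Moreover $Z_n\ge\exp(\frac12In^2-Cn\log n)$, and
\begin{equation}\label{conc}
\PP[\mathcal D_\eta\ge s]\le\exp\Big(-\frac{n^2s^2}2+Cn\log\frac1\eta\Big),\qquad \PP\big[d\ge\tfrac14n^{-1/3}\big]\le e^{-cn^{4/3}} .
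\end{equation}
In case II, $\PP[\min_jx_j\le e^{-\log^4n}]\le e^{-cn\log^4n}$.
\end{lemma}

\begin{proof}
By subharmonicity, the mean of $\log|z-w|$ over two of the circles is at least $\log\max(|x_j-x_l|,\eta)$. Therefore
\[
2\log\Delta_\eta+k\log\eta\le k^2\iint\log|z-w|\,d\nu\,d\nu=k^2\Big(2\int U\,d\nu-I-\mathcal D_\eta^2\Big),
\]
and $\int U\,d\nu\le\frac1k\sum U(x_j)+C\sqrt\eta$ gives \eqref{en}. We have $n!Z_n=\int|\Delta|\exp(n^2I-n\sum V(x_j))\,d\x$, which is at least $\exp(\frac12In^2-Cn)$ by Jensen's inequality with respect to $\mu^{\otimes n}$. The density \eqref{LOE} is thus at most
\[
\exp\Big(-\frac{n^2}2\mathcal D_\eta^2-n\sum_j(V-U)(x_j)+Cn\log\frac1\eta\Big).
\]
The remaining claims follow because $V\ge U$, $\int_0^\infty e^{U-V}\le C$, and in case II $V-U\ge c\log(1/x)$ near $0$.
\end{proof}

We identify a monic polynomial with its roots. The use of the basis $P/(x-x_j)$ in the next proof is due to Smith \cite{Smith}.

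\begin{lemma}\label{rough}
Let $\mathcal A$ be a nonempty set of monic irreducible integer polynomials of degree $k\le n$ with all roots in $[0,t]$. Then $\#\mathcal A\le n^{Ck}\max_{P\in\mathcal A}\Delta_{n^{-2}}(P)$.
\end{lemma}

\begin{proof}
Cut $[0,t]$ into cells of length at most $\delta=n^{-6}$ and sort $\mathcal A$ into at most $n^{Ck}$ classes, according to the cells containing the ordered roots. Fix a class and a member $P$ with roots $x_1<\dots<x_k$.

Write a polynomial of degree less than $k$ as $D=\sum w_jP/(x-x_j)$, where $w_j=D(x_j)/P'(x_j)$. By Euler's lemma, the vectors $w$ of the integer polynomials form the lattice dual to $\{(g(x_j))_j:g\in\Z[x]\}$. A nonzero vector of the latter has length at least $1$, since the product of its entries is a nonzero integer. The covering radius of a lattice in $\R^k$ times the minimal length in its dual is at most $k/2$, see \cite{Ban}. Hence the integer polynomials of degree less than $k$ have a fundamental domain $\mathcal C$ on which $|w|\le k$.

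Let $\Pi(z)=\prod_j(|z-x_j|+\delta)$. As $P_1$ runs through the class, the sets $P_1+\mathcal C$ are disjoint, have volume $1$ in the space of coefficients, and consist of monic polynomials bounded by $2n^8\Pi$. Evaluating at $z_j=x_j+j\delta$ shows that the class has at most $(4n^8)^k\prod_j\Pi(z_j)/\Delta(\mathbf z)$ members. In this quotient the diagonal factors are at most $1$, and a pair of roots at distance $s$ contributes at most
\[
\frac{(s+2n\delta)^2}{s+\delta}\le s+8n^2\delta\le(1+8n^{-2})\max(s,n^{-2}).\qedhere
\]
\end{proof}

In case II we have $y>0.92$, so both $\lambda y$ and $y/(\lambda(1-y)^2)$ exceed $2$. Put $\vartheta=0$ in case I and $\vartheta=\beta-\gamma\in[\frac1{10},\frac14]$ in case II. Then
\begin{equation}\label{positive}
U(x)\ge\vartheta\log x+c\qquad\text{on }J.
\end{equation}
Indeed $U\ge\log\lambda-1$ in case I, and $U(x)-\vartheta\log x=V(1)+\beta(x-1-\log x)$ in case II. This inequality is the source of the two thresholds.

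We now introduce the test functions. For $k\ge1$ let $\mathcal F_k$ consist of
\[
f(x)=\sum_{j=1}^k\xi_j\frac{x^j}j\quad\text{(case I)},\qquad f(x)=\xi_0\log x+\sum_{1\le|j|\le k}\xi_j\frac{x^j}{|j|}\quad\text{(case II)},
\]
with real $\xi_j$. We measure the frequency by $R(f)=\max_J|xf'(x)|$, and we write $F(f)=\E[e^{i\sum_jf(x_j)}]$ for the characteristic function. Statements about $\xi_{-k}$ concern case II only.

\begin{lemma}\label{laurent}
Let $f\in\mathcal F_k$ and $R=R(f)$.
\begin{enumerate}
\item[(a)] $R\ge2^k|\xi_{\pm k}|$ and $R\ge C^{-k}|\xi|$.
\item[(b)] Within distance $c/k^2$ of $J$ we have $|(xf')'|\le Ck^2R$ and $|f''|\le Ck^4R$.
\item[(c)] $\sigma^2(f)\ge2y\,4^k\xi_{\pm k}^2/(2k+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi(\zeta)=(\zeta+\sqrt y)/(1+\sqrt y\zeta)$, which is $1$ in case I, and let $H=\zeta\varphi$. By \eqref{zeta}, $xH=\lambda(\zeta+\sqrt y)^2$ and $H/x=\zeta^2/(\lambda(1+\sqrt y\zeta)^2)$. So $H^kxf'(x)$ is analytic in the disc, where it is bounded by $R$. Its value at $0$ is $\xi_k(\lambda y)^k$, and in case II its value at $-\sqrt y$ is $-\xi_{-k}(y/(\lambda(1-y)^2))^k$. This gives the first part of (a). The second holds because $x^{k+1}f'$ is a polynomial of degree at most $2k$ bounded by $2^kR$ on $[1,2]\subset J$.

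Within distance $c/k^2$ of $J$ we have $|H|\ge1-1/(2k)$, and so $|xf'|\le2R$. Cauchy's estimates give (b). In case I we also use that $xf'$ vanishes at $0\in J$, so that $|f'|\le\sup|(xf')'|$.

In case I, (c) follows from $kf_k=\lambda^k\xi_k$. In case II let $\Phi=\sum\Phi_j\zeta^j$ be $\varphi H^k$ or $\zeta H^k$. This is a Blaschke product of degree $2k+1$, so $\sum j\Phi_j^2=2k+1$. Also
\[
\sum_{j\ge1}jf_j\Phi_j=-\frac1{2\pi i}\oint_{|\zeta|=1}\Phi\,xf'(x)\,\frac{dx}x .
\]
In the disc $dx/x$ has simple poles at $0$ and $-\sqrt y$, with residues $-1$ and $1$. The integral therefore has modulus at least $\sqrt y\,2^k|\xi_k|$ for the first choice of $\Phi$ and $\sqrt y\,2^k|\xi_{-k}|$ for the second. Apply the Cauchy--Schwarz inequality.
\end{proof}

The following parameters are fixed from now on:
\[
\kappa=\lceil\log^2n\rceil,\qquad m=\lfloor n^{19/20}\rfloor,\qquad\tau=e^{-\log^{10}n},\qquad\omega=e^{-n\log n}.
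\]

\section{Gaussian approximation}

For bounded frequencies we need only the following.

\begin{prop}\label{clt}
For fixed $k$ and $f\in\mathcal F_k$,
\[
F(f)=\exp\Big(in\int f\,d\mu+i\,\mathfrak m(f)-\tfrac12\sigma^2(f)\Big)+o(1).
\]
\end{prop}

\begin{proof}
Choose $s\in(0,1]$ so that $n'=n/y+s$ is an integer. By passing to a subsequence we may assume that $\lambda$ and $s$ converge. Let $X$ be an $n\times n'$ matrix of independent standard real Gaussians. The eigenvalues of $\lambda yXX^T/n$ have density proportional to \eqref{LOE} times $\prod x_j^{-(1-s)/2}$. Let $\mu'$ be the Marchenko--Pastur law with mean $\lambda yn'/n$ and ratio $n/n'$. The theorem of Bai and Silverstein \cite[Theorem 1.1]{BS}, for identity covariance and written in terms of the coefficients $f_k$, says that for $f$ analytic near $J$ these eigenvalues satisfy
\[
\sum_jf(x_j)-n\int f\,d\mu'\ \longrightarrow\ \mathcal N\Big(\sum_{k\ge1}f_{2k},\ \sigma^2(f)\Big)\qquad\text{in distribution}.
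\]

We pass from $\mu$ to $\mu'$ by increasing $\lambda$ by $s\lambda y/n$ while $\lambda y$ stays fixed. The equation $\lambda yxG^2-(x-\lambda+\lambda y)G+1=0$ shows that the derivative of $G$ in this direction is $G/\sqrt{(x-a_-)(x-a_+)}$. Integrating against $f$ around $J$ and using \eqref{zeta},
\[
n\int f\,d(\mu'-\mu)=-s\sum_{k\ge1}(-\sqrt y)^kf_k+o(1).
\]
This finishes case I, where $s=1$.

In case II we still have to tilt by $\prod x_j^{(1-s)/2}$. This variable is bounded in $L^2$, because the determinant has mean $(\lambda y/n)^nn'!/(n'-n)!$, which is $O(1)$ by the choice of $y$. The tilt therefore shifts the limiting mean by $(1-s)/2$ times the limiting covariance with $\sum\log x_j$. The coefficients of $\log x$ are $-(-\sqrt y)^k/k$, so the shift is $-(1-s)\sum(-\sqrt y)^kf_k$.
\end{proof}

\begin{lemma}\label{theta}
The series \eqref{Theta} converges absolutely and $|\Theta_{n,t}-1|<10^{-20}$.
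\end{lemma}

\begin{proof}
Order the generators $M_k(x^{\pm1})$ by increasing $k$ and orthogonalize them modulo $\mathcal L$ for the form $2\pi^2\sigma^2$. By Lemma \ref{laurent}(c), the vector obtained from $M_k(x^{\pm1})$ has squared length at least $4\pi^2y4^k/(2k+1)\ge48k$. A Gaussian sum over a translate of $\Z$ is largest for $\Z$ itself. Summing over one generator at a time gives
\[
\sum_{f\in\mathcal M}e^{-2\pi^2\sigma^2(f^\perp)}\le\prod_{k\ge1}\Big(\sum_{\nu\in\Z}e^{-48k\nu^2}\Big)^2<1+10^{-20}.\qedhere
\]
\end{proof}

\section{Intermediate regime}

We now estimate $F$ by a complex change of variables, as in \cite[Proposition 3.2]{CJ}. It will be useful to allow a weight. Call a symmetric entire function $W$ on $\C^n$ \emph{admissible} if $W\ge0$ on $\R^n$ and
\[
\|W\|:=\sup\{|W(\mathbf z)|:|\Im z_j|\le1/n\text{ for all }j\}\le e^n .
\]
Write $F_W(f)=\E[W(\x)e^{i\sum f(x_j)}]$ and $\chi(x)=\max((x-a_-)(a_+-x),0)$.

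\begin{prop}\label{deform}
Let $W$ be admissible, $f\in\mathcal F_k$, $R=R(f)>0$ and $r=xf'/R$. Then
\[
|F_W(f)|\le C\|W\|\,\E\Big[\exp\Big(-\frac{cR}{nk^4}\sum_j\chi(x_j)r(x_j)^2\Big)\Big].
\]
\end{prop}

\begin{proof}
Let $h=c_0\chi r/(nk^4)$. This Lipschitz function vanishes outside $J$. By Lemma \ref{laurent}(b) we can fix $c_0$ so that $|h|,|h'|\le1/(2nk^2)$. Write $F_W(f)$ as an integral over $0<x_1<\dots<x_n$, where $|\Delta|=\Delta$, and substitute $x_j+sh(x_j)$ for $x_j$. For real $s$ with $|s|<2$ the value is unchanged. The resulting integral is analytic in $|s|<2$, so we may take $s=i$.

The Jacobian and the Vandermonde determinant then increase the modulus of the integrand by at most $(1+n^{-2})^{n(n+1)/4}\le C$. The factors $e^{-n\beta x_j}$ keep their modulus. In case II the factors $x_j^{\gamma n}$ contribute at most $\prod_j(1+h(x_j)^2/x_j^2)^{\gamma n/2}\le C$. Finally, by Taylor's formula and Lemma \ref{laurent}(b),
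\[
\Im f(x+ih)\ge hf'-Ck^4Rh^2\ge\frac{c_0R\chi r^2}{nk^4}\Big(\frac1{a_+}-\frac Cn\Big).\qedhere
\]
\end{proof}

\begin{cor}\label{inter}
If $k\le\kappa$ and $f\in\mathcal F_k$, then $|F(f)|\le C\exp(-cR(f)/k^9)+e^{-n}$.
\end{cor}

\begin{proof}
By Lemma \ref{laurent}(b), $|r|\ge1/2$ on a subinterval of $J$ of length $c/k^2$. On its middle third $\chi\ge c/k^2$, and this third has $\mu$-measure at least $c/k^3$. If $d(\x)\le n^{-1/3}$ it contains at least $cn/k^3$ of the points. Combine Proposition \ref{deform} with \eqref{conc}.
\end{proof}

\section{Large regime}

For large frequencies we need many more than $\sqrt n$ traces, which is beyond the reach of the estimate used in \cite[Section 4]{CJ}. We show instead that a configuration on which $r$ is exponentially small has energy far from the equilibrium value.

\begin{prop}\label{large}
Let $W$ be admissible, $\kappa\le k\le m$, $f\in\mathcal F_k$ and $R(f)\ge2^k$. Then $|F_W(f)|\le e^{-cn^2}$.
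\end{prop}

\begin{proof}
Put $s=2^{-k/4}$ and $J'=[a_-+1/n,a_+-1/n]$. Suppose that $|r(x_j)|\ge s/2$ for some $x_j\in J'$. Then the exponent in Proposition \ref{deform} is below $-c2^{k/2}/(n^2k^4)\le-n^2$. It is thus enough to bound by $e^{-cn^2}$ the probability of the event $\Omega$ that $|r(x_j)|<s/2$ for all $x_j\in J'$.

Consider the function
\[
\phi(z)=\frac1k\log\frac{\min(\max(|r(z)|,s),1)}s\in[0,1],\qquad z\in\C .
\]
Since $r$ is rational of degree at most $2k$, conformal invariance gives $\|\nabla\phi\|_{L^2}^2\le2k\cdot2\pi\log(1/s)/k^2\le C$.

We claim that $\int\phi\,d\mu\ge c$. Remez's inequality \cite[Section 5.1]{BE} says that a polynomial of degree $2k$ which is bounded by $1$ on a proportion $1-\epsilon\ge1/2$ of an interval is bounded by $e^{Ck\sqrt\epsilon}$ on all of it. In case I apply it to $r$ on $J$. In case II apply it to $x^kr$ on a subinterval of $J$ which contains a point with $|r|=1$ and whose endpoints have ratio $2^{1/16}$. In both cases $|r|\ge2^{-k/8}$ on a subset of $J$ of Lebesgue measure at least $c$, and hence of $\mu$-measure at least $c$. There $\phi\ge\frac18\log2$, which proves the claim.

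Take $\eta=e^{-k}$. On $\Omega$, Lemma \ref{laurent}(b) shows that $\phi$ vanishes on the circle of radius $\eta$ about each $x_j\in J'$. If $d(\x)$ is below a small enough constant, the proportion of points outside $J'$ is less than $\frac12\int\phi\,d\mu$, and \eqref{dirichlet} gives $\mathcal D_\eta\ge c$. Otherwise $\mathcal D_\eta\ge c$ holds as well. By \eqref{conc}, $\PP[\Omega]\le\exp(-cn^2+Cnm)$.
\end{proof}

\section{Poisson summation}

Let $\mathcal V$ be the set of monic real polynomials of degree $n$ with positive roots. We label the extreme coefficients $b_k$ and the power sums $u_k$ of a polynomial by
\begin{equation}\label{newton}
\begin{aligned}
\prod_j(1-x_jz)&=1+\sum_{k\ge1}b_k(-z)^k=\exp\Big(-\sum_{k\ge1}u_kz^k\Big),\\
\prod_j(x_j-z)&=\sum_{k\ge0}b_{-k}(-z)^k=\exp\Big(u_0-\sum_{k\ge1}u_{-k}z^k\Big).
\end{aligned}
\end{equation}
Thus $b_1$ is the trace, $b_0$ is the norm and $\sum_jf(x_j)=\sum_k\xi_ku_k$. The Jacobian from roots to coefficients is $|\Delta|$, so $\PP$ has density $Z_n^{-1}e^{-n\beta(b_1-t)}b_0^{\gamma n}$ on $\mathcal V$.

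Let $l=\lfloor\vartheta m\rfloor$ and
\[
K_1=\{k\in\Z:-l<k<m-l\},\qquad K_0=K_1\cap[-\kappa,\kappa].
\]
Below, $K$ is an interval of integers between $K_0$ and $K_1$. By \eqref{newton} the vectors $b_K=(b_k)_{k\in K}$ and $u_K$ determine each other. The change of variables is triangular, with $\partial u_k/\partial b_k=\pm1$ for $k\ge1$ and $\pm1/b_0$ for $k\le0$.

We smooth these coordinates very slightly. Let $Y_k$ be independent variables, independent of $\x$, with a fixed smooth even density $\psi\le1$ supported in $[-1,1]$. For a weight $W\ge0$ let $p_K^W$ be the smooth density of $u_K+\omega Y_K$ under $W\,d\PP$. Its Fourier transform is $F_W(f)\prod_k\hat\psi(\omega\xi_k)$. Let $\pi_K^W$ be the same density in the coordinates $b_K$. We omit $W$ when $W=1$.

A polynomial in $\mathcal V$ of trace at most $2t$ has coefficients bounded by $e^{2t}$. For such a polynomial \eqref{newton} shows that
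\begin{equation}\label{blur}
\text{changing each $u_k$, $k\in K$, by at most $\omega$ changes each $b_k$ by at most }\omega e^{Cn}.
\end{equation}

The rounding in the next section will use an operator close to the identity. Put $z(x)=e^{i\tau}x-\tau$ in case I and $z(x)=e^{i\tau}x$ in case II, and for real polynomials of degree at most $n$ define
\[
(SP)(x)=\frac{\Re P(z(x))}{\cos n\tau},\qquad x\in\R .
\]
It preserves monic polynomials of degree $n$. In the basis of monomials it is triangular in case I and diagonal in case II, with diagonal entries $1+O(\tau)$. In particular it acts on each $b_K$.

Let $\mathcal G$ be the set of monic integer polynomials of degree $n$ with $b_1=t$ and, in case II, with $b_0$ equal to a given integer $N\ge1$. In case I we put $N=1$ in all formulas. Let $\mathcal G_K$ be the set of their vectors $b_K$, and let $\varepsilon\in\{-1,0,1\}$. On $S^\varepsilon\mathcal G$ we have $b_1=t+O(n\tau)$ and, in case II, $b_0=N(1+O(\tau))$. By \eqref{blur} each $\x$ contributes to $\pi^W_{K_0}(b)$ for at most one $b\in S^\varepsilon\mathcal G_{K_0}$. Hence for every $W\ge0$
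\begin{equation}\label{comb}
\sum_{b\in S^\varepsilon\mathcal G_{K_0}}\pi^W_{K_0}(b)\le2\omega^{-|K_0|}\E W\le e^{Cn\log^3n}\,\E W .
\end{equation}

We first remove the coefficients outside $K_0$.

\begin{prop}\label{telescope}
Let $W$ be admissible and $\mathcal A\subset S^\varepsilon\mathcal G_{K_0}$. Then, uniformly in $\mathcal A$ and $N$,
\[
\sum_{b\in S^\varepsilon\mathcal G_{K_1},\ b_{K_0}\in\mathcal A}\pi^W_{K_1}(b)=(1+o(1))\sum_{b\in\mathcal A}\pi^W_{K_0}(b)+O(e^{-cn^2}).
\]
\end{prop}

\begin{proof}
Add the indices in $K_1\setminus K_0$ one at a time, in order of increasing modulus. Let $K'=K\cup\{k\}$ be one step, and fix $b\in S^\varepsilon\mathcal G_K$ with power sums $u$. Over the extensions $b'\in S^\varepsilon\mathcal G_{K'}$ of $b$, the coordinate $b_k$ runs through an arithmetic progression with step $s_k=1+O(\tau)$. So $u_k$ runs through one with step $\delta\le2$, equal to $s_k$ or $s_k/b_0$. Poisson summation in $u_k$ and Fourier inversion in the other variables give
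\[
\Big|\delta\sum_{u_k}p^W_{K'}(u,u_k)-p^W_K(u)\Big|\le\sum_{\xi_k\in\frac{2\pi}\delta\Z\setminus\{0\}}\ \int_{\R^K}|F_W(f)|\prod_{j\in K'}|\hat\psi(\omega\xi_j)|\,d\xi_K .
\]
Here $f\in\mathcal F_{|k|}$ and $|\xi_k|\ge\pi$, so $R(f)\ge2^{|k|}$ by Lemma \ref{laurent}(a). By Proposition \ref{large} the right-hand side is at most $e^{-cn^2}(C/\omega)^m$. Since $mn\log n=o(n^2)$,
\[
s_k\sum_{b'}\pi^W_{K'}(b')=\pi^W_K(b)+O(e^{-cn^2}).
\]
By \eqref{blur} the densities on both sides vanish for all but $e^{Cnm}$ points $b$. Sum over these and over the fewer than $m$ steps, and use $\prod s_k=1+o(1)$.
\end{proof}

Let $\mathfrak g$ be the density at the origin of the Gaussian vector with means $\mathfrak m$ and covariances $\sigma^2$, indexed by $x$ in case I and by $x$ and $\log x$ in case II. The means are $\lambda y$ and $\Lambda/2$, the variances are $2\lambda^2y$ and $2\Lambda$, and the covariance is $2\lambda y$. Thus
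\begin{equation}\label{g}
\mathfrak g=\frac{e^{-1/4}}{2\sqrt\pi\lambda}\ \text{ (case I)},\qquad\mathfrak g=\frac{\exp\big(-\frac y4-\frac{(\Lambda-2y)^2}{16(\Lambda-y)}\big)}{4\pi\lambda\sqrt{y(\Lambda-y)}}\ \text{ (case II)}.
\end{equation}
Call $b\in\mathcal G_{K_0}$ \emph{moderate} if all $|b_k|\le\exp(\log^7n)$. For a polynomial in $\mathcal V$ and $k\ge1$ we have
\begin{equation}\label{coef}
b_k\le b_1^k,\qquad b_{-k}\le b_0(n/\min_jx_j)^k .
\end{equation}

\begin{prop}\label{mainterm}
The sum of $\pi_{K_0}(S^\varepsilon b)$ over the moderate $b\in\mathcal G_{K_0}$ is at most $\exp(C\log^9n)$. If $N=1$, it equals $\mathfrak g\,\Theta_{n,t}+o(1)$.
\end{prop}

\begin{proof}
By Lemma \ref{laurent}(a), the frequencies with $R\le2^\kappa$ satisfy $|\xi|\le C^\kappa$. Proposition \ref{large} applies to all others. By Fourier inversion $p_{K_0}$ and its gradient are therefore bounded by $e^{C\kappa^2}$. There are at most $\exp(C\log^9n)$ moderate points, which proves the first claim.

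Let $N=1$. Near the moderate points the derivatives of $b\mapsto u$ are at most $\exp(C\log^9n)$, by \eqref{newton}. Also $S^\varepsilon$ moves them by at most $\tau\exp(C\log^7n)$. Replacing $\varepsilon$ by $0$ thus changes the sum by at most $\tau\exp(C\log^9n)=o(1)$.

By \eqref{blur} and \eqref{coef}, points that are not moderate receive a contribution only in case II, and only from configurations with $\min x_j\le e^{-\log^4n}$. By \eqref{comb} and Lemma \ref{energy} their total is $o(1)$. It remains to evaluate $\Sigma=\sum_{b\in\mathcal G_{K_0}}\pi_{K_0}(b)$.

We have $\prod_j(1-x_jz)=\prod_k(1-z^k)^{e_k}$ with $e_k=\sum_jM_k(x_j)$. So $b_1,\dots,b_\kappa$ are integers exactly when $e_1,\dots,e_\kappa$ are. When $b_0=1$ the same holds for $b_{-k}$ and $\sum_jM_k(1/x_j)$. These new coordinates are linear in $u$, with determinant one. We use Poisson summation in all of them except the trace and, in case II, $u_0$, for which we use Fourier inversion:
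\begin{equation}\label{poisson}
\Sigma=\sum_{f\in\mathcal M\cap\mathcal F_\kappa}\int F(g)\,e^{-2\pi is_1t}\prod_{j\in K_0}\hat\psi(\omega\xi_j)\,ds,\qquad g=2\pi(f+s_1x+s_0\log x).
\end{equation}
Here the $\xi_j$ are the coefficients of $g$, and $s_0$ is absent in case I.

The part with $R(g)>2^\kappa$ is at most $e^{-cn^2}(C/\omega)^{|K_0|}=o(1)$. For the rest, let $k\ge1$ be minimal with $f\in\mathcal F_k$ and let $\nu$ be the vector of integer coordinates of $f$. Lemma \ref{laurent}(a) gives $2^k\le2+R(g)$, and then $|(\nu,s)|\le C^kR(g)\le(2+R(g))^C$. By Corollary \ref{inter},
\[
|F(g)|\le C\exp\big(-c2^{ck}-c|(\nu,s)|^c\big)+e^{-n}.
\]
The term $e^{-n}$ contributes at most $e^{-n+C\kappa^2}$. The first term does not depend on $n$, and its total mass is at most $\sum_k(Ck)^{Ck}e^{-c2^{ck}}<\infty$. Letting $n\to\infty$ shows that it also bounds the Gaussian approximation of $F(g)$.

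By dominated convergence we may therefore insert Proposition \ref{clt} in \eqref{poisson}. Note that $n\int g\,d\mu-2\pi s_1t=2\pi n\int f\,d\mu$. Write $g/2\pi=f^\perp+\ell$ with $\ell\in\mathcal L$, so that $\sigma^2(g/2\pi)=\sigma^2(f^\perp)+\sigma^2(\ell)$. The integral over $\ell$ is $\mathfrak g$, and the sum over $f$ is $\Theta_{n,t}$.
\end{proof}

Finally we show that configurations far from equilibrium do not matter.

\begin{cor}\label{typical}
Let $N=1$ and $\mathcal T=\{P\in\mathcal V:d(P)\le n^{-1/3}\}$. Then
\[
\sum_{b\in S^{-1}\mathcal G_{K_1}}\pi_{K_1}^{1_{\mathcal T}}(b)\ge\mathfrak g\,\Theta_{n,t}-o(1).
\]
\end{cor}

\begin{proof}
With the weight $1$ in place of $1_{\mathcal T}$ this follows from Propositions \ref{telescope} and \ref{mainterm}. Let $\mathbf g$ be a standard Gaussian vector in $\R^n$, and let $W(\x)$ be the probability that $d(\x+\mathbf g/n)\ge\frac12n^{-1/3}$. As a Gaussian convolution, $W$ is entire and $|W(\mathbf z)|\le\exp(n^2|\Im\mathbf z|^2/2)$. So it is admissible.

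Outside an event of probability $e^{-cn^2}$ we have $|\mathbf g|\le n$, and then adding $\mathbf g/n$ changes $d$ by at most $n^{-1/2}$. Hence $1-1_{\mathcal T}\le2W$, and $\E W\le e^{-cn^{4/3}}$ by \eqref{conc}. Proposition \ref{telescope} and \eqref{comb} show that the sum with weight $W$ is $o(1)$.
\end{proof}

\section{Proof of the main Theorems}

Two lemmas are needed to round the middle coefficients. We then bound $A(n,t)$ from above and from below, and finish with the sharpness of the thresholds.

The polynomials with a given $b_{K_1}$ form a translate of
\[
\mathcal E=\operatorname{span}\{x^j:l\le j\le l+n-m\},
\]
and $S\mathcal E=\mathcal E$ with determinant $1+o(1)$. Call a real polynomial $D$ of degree less than $n$ \emph{small} if $|D|\le e^{nU-cm}$ on $J$. By the maximum principle this then holds on $\C$. For $x\ge0$ we have
\begin{equation}\label{Uz}
|U(z(x))-U(x)|\le1/n .
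\end{equation}
For $x\le n^2$ this follows from H\"older continuity, and for larger $x$ from $U(z)=\log|z|+O(1/|z|)$. So, after decreasing $c$, smallness is preserved by $S$ and by sums of a bounded number of terms. A polynomial of degree less than $n$ with coefficients at most $\omega e^{Cn}$ is small.

\begin{lemma}\label{box}
Let $1\le L\le e^{\sqrt n}$ be an integer and $l_0=\lfloor\vartheta n\rfloor$. The lattice of integer polynomials in $\mathcal E$ whose coefficient of $x^{l_0}$ is divisible by $L$ has a fundamental domain $\mathcal B_L\subset\mathcal E$ consisting of small polynomials. The polynomial $Lx^{l_0}$ is small.
\end{lemma}

\begin{proof}
Let $T_0=1$. For $1\le j\le n$ let $T_j$ be monic of degree $j$, with one zero in each of $j$ consecutive subintervals of $J$ of $\mu$-measure $1/j$. The sum of a function over these zeros differs from $j$ times its integral by at most its total variation on $J$. Applying this to $s\mapsto\log\max(|x-s|,n^{-2})$ gives $|T_j|\le n^Ce^{jU}$ on $J$. In case II, applying it to $\log s$ gives $c\le|T_j(0)|\le C$, because $U(0)=0$.

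Put $l_j=\lfloor\vartheta(n-j)\rfloor$ for $0\le j\le n-m$. By \eqref{positive},
\[
|x^{l_j}T_j(x)|\le n^Ce^{nU(x)-c(n-j)}\qquad\text{on }J .
\]
The exponents occurring in $x^{l_j}T_j$ lie in $[l_j,l_j+j]$. As $j$ increases by one, this interval gains exactly one integer, at one of its ends, and always at the upper end in case I. The last interval is the one defining $\mathcal E$. Let $D_j$ be the multiple of $x^{l_j}T_j$ in which the new monomial has coefficient $1$. The multiplier is bounded, and the $D_j$ form a unitriangular basis of $\mathcal E$ with $D_0=x^{l_0}$. We can therefore take
\[
\mathcal B_L=\Big\{\sum_js_jD_j:\ 0\le s_0<L,\ 0\le s_j<1\text{ for }j\ge1\Big\}.\qedhere
\]
\end{proof}

Rounding could destroy the reality of nearly equal roots. The operator $S$ prevents this, by a quantitative form of the Hermite--Biehler argument.

\begin{lemma}\label{margin}
Let $P\in\mathcal T$ have trace at most $2t$ and, in case II, norm at least $1/2$. Then $SP+D\in\mathcal V$ for every small $D$.
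\end{lemma}

\begin{proof}
We first show that for $x\ge0$ and $z=z(x)$,
\begin{equation}\label{lower}
\log|P(z)|\ge nU(x)-n^{9/10}.
\end{equation}
In case I, and in case II when $x\ge\tau$, the distance from $z$ to $[0,\infty)$ is at least $\tau^3$. Let $\eta=n^{-2/9}$. On $[0,2t]$ the function $s\mapsto\log\max(|z-s|,\eta)$ has Lipschitz constant and oscillation at most $1/\eta$. Its sum over the roots is thus at least $nU(z)-n^{8/9}$. At most $Cn(\sqrt\eta+n^{-1/3}/\eta)\le Cn^{8/9}$ roots lie within $\eta$ of $z$, and removing the truncation costs at most $3\log^{10}n$ for each. Together with \eqref{Uz} this gives \eqref{lower}.

In case II with $x<\tau$, use $|z-x_j|\ge x_j\sin\tau$ for the at most $Cn^{2/3}$ roots below $a_-/2$, and $|z-x_j|\ge x_j(1-C\tau)$ for the others. Since $\prod x_j\ge1/2$ and $nU(x)\le1$, we again obtain \eqref{lower}.

As $x$ goes from $0$ to $\infty$, the argument of each factor $z(x)-x_j$ moves continuously from $\pi$ to $\tau$. So there are points $0=w_n<w_{n-1}<\dots<w_1$ at which $P(z(w_j))$ has argument $j\pi$, and there
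\[
(-1)^jSP(w_j)\ge|P(z(w_j))|>|D(w_j)| .
\]
The monic polynomial $SP+D$ therefore has a root between any two consecutive $w_j$, and one beyond $w_1$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
For $b\in S^{\pm1}\mathcal G_{K_1}$ let $b^Y$ be the point with power sums $u(b)-\omega Y$. Let $D_{b,Y}$ be the polynomial, with zero coefficients in $\mathcal E$, whose addition changes $b$ into $b^Y$. By \eqref{blur} it is small whenever $b$ or $b^Y$ comes from a polynomial in $\mathcal V$. The density of $\PP$ on $\mathcal V$ depends only on $b_{K_1}$, so for a Borel set $\mathcal A\subset\mathcal V$
\begin{equation}\label{slice}
\E_Y\vol\{P\in\mathcal A:b_{K_1}(P)=b^Y\}=(1+o(1))\,Z_nN^{-\gamma n}\,\pi_{K_1}^{1_{\mathcal A}}(b),
\end{equation}
uniformly in $b$ and $N$. Here $\vol$ is Lebesgue measure on the translates of $\mathcal E$.

\emph{Upper bound.} For a polynomial counted by $A(n,t)$, inequality \eqref{en} with $\eta=n^{-2}$ reads
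\begin{equation}\label{disc}
\log\Delta_\eta\le\frac{In^2}2-\frac{n^2}2\mathcal D_\eta^2-\gamma n\log b_0-n\sum_j(V-U)(x_j)+2n\log n .
\end{equation}
The three subtracted terms are nonnegative. By Lemma \ref{rough} and the lower bound for $Z_n$, all but $o(Z_n)$ of these polynomials lie in $\mathcal T$ and, in case II, have $b_0$ and $1/\min x_j$ below $e^{\log^4n}$. By \eqref{coef} their vectors $b_{K_0}$ are moderate.

Fix $N$ and let $P$ run through those of them that lie in $\mathcal G$. The sets $S(P+\mathcal B_1)$ are disjoint and have volume $1+o(1)$. With $b=b_{K_1}(SP)$, Lemma \ref{margin} shows that $S(P+\mathcal B_1)+D_{b,Y}\subset\mathcal V$ for every $Y$. By \eqref{slice} and Proposition \ref{telescope}, the number of such $P$ is at most
\[
(1+o(1))\,Z_nN^{-\gamma n}\Big(\sum_{b\in\mathcal G_{K_0}\text{ moderate}}\pi_{K_0}(Sb)+o(1)\Big).
\]
In case II, Proposition \ref{mainterm} shows that the terms with $N\ge2$ add up to $o(Z_n)$. In both cases it gives
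\begin{equation}\label{upper}
A(n,t)\le(\mathfrak g\,\Theta_{n,t}+o(1))Z_n .
\end{equation}

\emph{Lower bound.} Let $N=1$ and $L=\lfloor e^{\sqrt n}\rfloor$. Let $\mathcal G'$ consist of the $Q\in\mathcal G$ whose coefficient of $x^{l_0}$ is divisible by $L$. Call $Q\in\mathcal G'$ \emph{good} if the $L$ polynomials $Q+jx^{l_0}$, $0\le j<L$, all lie in $\mathcal V$.

Fix $Y$, and let $P\in\mathcal T$ satisfy $b_{K_1}(P)=b^Y$ with $b\in S^{-1}\mathcal G_{K_1}$. Then $S(P-D_{b,Y})\in Q+\mathcal B_L$ for a unique $Q\in\mathcal G'$. Each $Q+jx^{l_0}$ differs from $SP$ by a small polynomial, so $Q$ is good by Lemma \ref{margin}. Since $\mathcal B_L$ has volume $L$, comparing volumes and averaging over $Y$ gives, by \eqref{slice} and Corollary \ref{typical},
\begin{equation}\label{good}
L\cdot\#\{Q\text{ good}\}\ge(\mathfrak g\,\Theta_{n,t}-o(1))Z_n .
\end{equation}

It remains to discard the reducible polynomials. There are at most $\kappa t^{\kappa^2}=o(L)$ monic integer polynomials of degree between $1$ and $\kappa$ with positive roots of sum at most $t$. For a given $Q$, each of them divides at most one $Q+jx^{l_0}$. So a proportion $o(1)$ of the polynomials in \eqref{good} have a factor of degree at most $\kappa$.

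Now consider products of at least two irreducible factors with positive roots, of degrees $k_1\ge k_2\ge\dots>\kappa$ and traces $t_1,t_2,\dots$. There are at most $2^{n+t}$ choices for these numbers. Each factor has norm at least $1$, so $t_j\ge k_j$. For the same reason Lemma \ref{rough}, \eqref{en} and $U\le V$ bound the number of choices for the $j$th factor by
\[
\exp\Big(\tfrac12Ik_j^2+\beta k_j(t_j-\lambda k_j)+Ck_j\log n\Big).
\]
Put $s=\sum_{j<j'}k_jk_{j'}\ge\kappa n/2$. Then $\sum k_j^2=n^2-2s$, and
\[
\sum_jk_j(t_j-\lambda k_j)=\sum_j(k_1-k_j)(\lambda k_j-t_j)\le(\lambda-1)s .
\]
The number of such products is therefore at most $\exp(\frac12In^2-V(1)\kappa n/2+Cn\log n)$. Since $V(1)\ge c$, this is $o(Z_n)$.

Hence \eqref{good} matches \eqref{upper}, and $A(n,t)=(\mathfrak g\,\Theta_{n,t}+o(1))Z_n$. By Lemma \ref{theta}, almost all polynomials counted by $A(n,t)$ occur in \eqref{good}. In case II they have norm $1$, and with \eqref{g} this proves Theorem \ref{main2}.

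In case I we have $l_0=0$, so at most one of the $L$ polynomials attached to a good $Q$ has norm $1$. Under $\PP$ the trace has the gamma distribution with shape $q$ and rate $n\beta$. Its density at $t$ is $\mathfrak g+o(1)$ by Stirling's formula. This density times $Z_n$ is the volume of the set of polynomials in $\mathcal V$ with trace $t$. By \eqref{Z} and the duplication formula it equals $v_n(t)$. This proves Theorem \ref{main1}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Lemma \ref{rough} and \eqref{disc} hold for $7/4\le\lambda<e$ and give $A(n,t)\le\exp(\frac12In^2+Cn\log n)$. Stirling's formula gives $\log v_n(t)=\frac12(\log\lambda-\frac12)n^2+O(n\log n)$. Since $\log\lambda<y$,
\[
I-\Big(\log\lambda-\frac12\Big)=\frac12\Big(\frac{1-y}y\log\lambda+\log y\Big)<\frac{1-y+\log y}2<0,
\]
which proves the first claim.

If $\lambda<\lambda_*$, then $U(1)=V(1)<0$. For a large constant $T$ let $\phi(x)=\log\min(\max(|x-1|,1/T),T)$, so that $\int\phi\,d\mu\le U(1)/2$. A polynomial counted by $A(n,t)$ has $|P(1)|\ge1$, and hence
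\[
\frac1n\sum_j\phi(x_j)\ge\frac1n\log|P(1)|-\frac\lambda T\ge\frac{U(1)}4 .
\]
Thus $\mathcal D_\eta(P)\ge c$ in \eqref{disc}. The second claim now follows from Lemma \ref{rough} and the lower bound for $Z_n$.
\end{proof}

\end{document}
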